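\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\ol}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\md}{mod}

\begin{document}

\title{Removability of basin boundaries for Newton maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be the Newton map of a polynomial with three or more distinct roots. Wang, Yin and Zeng proved that every component of a root basin of $f$ has locally connected boundary. We prove that these boundaries also have zero area and are conformally removable, with no assumption on the critical orbits. The same holds for every closed subset of their union. In particular, an immediate root basin of degree two is bounded by a Jordan curve that is determined by its conformal welding.
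\end{abstract}

\maketitle

\section{Introduction}

Newton's method searches for the roots of a polynomial $p$ by iterating the rational map
$$f(z)=z-\frac{p(z)}{p'(z)},$$
the \emph{Newton map} of $p$. Its global study began with Schr\"oder and Cayley. They found that when $p$ is quadratic, a straight line divides the starting points leading to one root from those leading to the other. Once $p$ has three distinct roots the dividing sets become fractal, and one asks which good properties of the line survive.

The points attracted to a given root form its \emph{root basin}, and the component containing the root is its \emph{immediate root basin}. By Shishikura \cite{Sh}, all components of root basins are simply connected. Their boundaries were studied for cubic polynomials by Roesch \cite{Ro}, using puzzles. Wang, Yin and Zeng \cite{WYZ} treated every degree. They proved that an immediate root basin $B$ always has locally connected boundary, and that this boundary is a Jordan curve exactly when $\deg(f|_B)=2$. Local connectivity was also obtained by Drach and Schleicher \cite{DS}, who gave in addition a criterion for local connectivity of the whole Julia set. By a theorem of Zeng \cite{Ze}, the criterion applies when there is no irrationally indifferent cycle.

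These results concern the topology of $\partial B$. A Jordan curve may still have positive area, and a curve of zero area may still fail to be removable. We call a closed set $E\subseteq\EC$ \emph{conformally removable} if, for every open set $U$, each continuous injection $h:U\to\EC$ that is holomorphic on $U\setminus E$ is holomorphic on $U$. Our main result is that neither pathology occurs for Newton maps.

\begin{theorem}\label{main}
Let $f$ be the Newton map of a polynomial with at least three distinct roots, and let $Z_f$ be the union of the boundaries of all components of its root basins. Then $Z_f$ has zero area, and every closed subset of $\EC$ contained in $Z_f$ is conformally removable.
\end{theorem}

Thus, under the same hypothesis as in \cite{WYZ}, each of these boundaries is a locally connected, conformally removable continuum of zero area. The statement about Jordan curves is strengthened as follows.

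\begin{corollary}\label{welding}
If $B$ is an immediate root basin with $\deg(f|_B)=2$, then every Jordan curve with the same welding homeomorphism as $\partial B$ is a M\"obius image of $\partial B$.
\end{corollary}

Most removability theorems in dynamics assume some expansion. Boundaries of John and H\"older domains are removable \cite{JS}, and there are results under summability conditions \cite{GS} and for geometrically finite polynomials \cite{LMMN}. The work closest to ours is Kahn's theorem \cite{Ka} that the Julia sets of Yoccoz quadratic polynomials are removable. In the recurrent case, his proof uses a divergent series of moduli that is specific to one simple critical point. In higher degree, as far as we know, even the area of non-renormalizable Julia sets is unknown in general. The quartic Fibonacci map was settled only recently by Zhang \cite{Zh}. In Theorem \ref{main}, the boundary $\partial B$ may contain any number of recurrent critical points, of any orders.

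What replaces the divergent series is the following property of $B$. When one puzzle piece covers another, with whatever degree, a smaller piece in the target has at most one lift that meets $B$. We use this twice near a persistently recurrent critical point. First, it makes the area of the relevant pieces decay exponentially along the principal nest. Second, it makes the cost of flattening a function on those pieces grow subexponentially, although their degrees may grow exponentially. The second estimate, Proposition \ref{subexp}, is the main new step.

The puzzle and its complex bounds are quoted from \cite{WYZ}. The scheme of modifying a function piece by piece, at a conformally invariant cost, comes from Kahn \cite{Ka}. Testing removability with locally constant functions goes back to Hedberg \cite{He}. Crossing a fractal through a Cantor set of well accessible points has precedents in \cite{Ka,KMS}. The covering argument in Section \ref{sec:bd} follows \cite{HK,JS}.

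\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:pre} states the results we quote. They divide the points of $\partial B$ that are not pre-periodic into two types.

In Section \ref{sec:cross} we surround points of $\partial B$ by families of loops that have positive modulus and meet $\partial B$ in finite sets.

In Section \ref{sec:bd} we pull these loops back to treat the points of bounded degree type.

In Section \ref{sec:pr} we show that the points of persistently recurrent type lie in countably many compact sets that are negligible for extremal distance.

Section \ref{sec:proof} combines the two cases.

\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item $J(f)$ is the Julia set, $B_f$ is the union of the root basins, and $\omega(z)$ is the limit set of the orbit of $z$.
\item $U'\Subset U$ means that $\ol{U'}$ is a compact subset of $U$. For a round disk $\Delta$, the concentric disk of twice the radius is $2\Delta$.
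\item $\dist_U$ is the hyperbolic distance in a Jordan disk $U$, with curvature $-1$.
\item $\md$ is the modulus of an annulus, with $\md\{1<|z|<R\}=\frac1{2\pi}\log R$, and $\Mod$ is the modulus of a curve family. \emph{Almost every curve} means every curve outside a family of modulus zero.
\item $A$ denotes a positive constant that may change from line to line.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{A reduction}\label{reduction}
The class of conformally removable sets of zero area is quasiconformally invariant. Indeed, let $E$ be such a set, let $\Psi$ be quasiconformal near $E$, and let $h$ be a continuous injection that is holomorphic off $\Psi(E)$. The measurable Riemann mapping theorem gives a quasiconformal map $\Phi$ such that $\Phi\circ h\circ\Psi$ is holomorphic off $E$, hence holomorphic. So $h$ is quasiconformal. It is conformal almost everywhere, and therefore holomorphic.

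By the surgery recalled in \cite[Section 2]{WYZ}, we may thus assume that every critical point in $B_f$ is eventually mapped to a root.

Until Section \ref{sec:proof} we fix an immediate root basin $B$ and write $X=\partial B$. The map $f|_B$ is conjugate to a power map of the unit disk, and critical orbits meet $B$ only at the root. We use a M\"obius coordinate that places this root at infinity, so that $J(f)$ is a compact subset of $\C$. Let $\beta$ be the repelling fixed point of $f$, and let $\Omega=\bigcup_{k\ge0}f^{-k}(\beta)$.

\subsection{Puzzles and ends}
We use the following properties of the puzzle constructed in \cite{WYZ}. The numbers in parentheses refer to the arXiv version of that paper.

\smallskip
\noindent\textbf{(P1)} (Section 5.1, Lemma 5.2.) There are finitely many pieces of each depth $n\geq0$. They are disjoint Jordan disks, bounded in our coordinate, and they cover $J(f)$ except for a finite subset of $\Omega$. Any two pieces are nested or disjoint. The pieces of depth $n+1$ are the components of the preimages of the pieces of depth $n$. The boundary of a piece consists of finitely many points of $\Omega$ and finitely many open arcs between them, each lying in a component of $B_f$. We call these arcs \emph{sides}. The piece of depth $n$ containing $z$ is denoted by $P_n(z)$.

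\smallskip
\noindent\textbf{(P2)} (Lemma 5.2 and its proof.) If a piece $P$ meets $B$, then $P\cap B$ is a single sector, bounded in $B$ by two internal rays and an equipotential. In particular, $P\cap B$ is connected and simply connected, and it omits the root.

\smallskip
\noindent\textbf{(P3)} (Propositions 5.1 and 5.3.) For $y\in J(f)$, let $Y_n(y)$ be the union of the closed pieces of depth $n$ that contain $y$. This is a neighborhood of $y$, and $\ee(y)=\bigcap_nY_n(y)$ is the \emph{end} of $y$. If $y$ lies in a piece $P$, then $Y_n(y)\subseteq P$ for large $n$.

If $w\in\Omega$, then $\ee(w)=\{w\}$. For large $n$ the pieces forming $Y_n(w)$ are arranged cyclically around $w$, consecutive ones being separated by an arc of an internal ray landing at $w$. The map $f^n$ sends each of them conformally onto a piece of depth $0$.

\smallskip
\noindent\textbf{(P4)} (Section 6, Lemma 7.1.) A wandering end is a single point. So is a periodic end whose cycle contains no critical point.

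\smallskip
\noindent\textbf{(P5)} (Propositions 6.4, 6.5, 7.2 and Lemma 6.6; the pair $P'\Subset P$ is produced in the proof of Proposition 6.2.) A point $z\in X$ that is not pre-periodic has a wandering end, and is of at least one of the following types.
\begin{itemize}
\item \emph{Bounded degree type.} There are pieces $P'\Subset P$, with $P$ of depth $0$, and times $n_k\to\infty$ such that $f^{n_k}(z)\in P'$ and the degrees of $f^{n_k}:P_{n_k}(z)\to P$ are bounded.
\item \emph{Persistently recurrent type.} The set $\Lambda=\omega(z)$ contains a persistently recurrent critical point $c$. Every $x\in\Lambda$ has a wandering end and satisfies $\omega(x)=\Lambda$.
\end{itemize}

\noindent\textbf{(P6)} (Theorem 6.7, which rests on \cite{KSS,KL,KS,QY}.) In the second case there are pieces
$$Q_1\supset Q_1'\supset Q_2\supset Q_2'\supset\cdots$$
containing $c$, and constants $D_0$ and $m>0$, such that for every $j$ an iterate of $f$ maps $Q_{j+1}$ onto $Q_j$ with degree at most $D_0$, and
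$$\Lambda\cap Q_j\subseteq Q_j',\qquad \md(Q_j\setminus\ol{Q_j'})\geq m.$$
Here we have dropped finitely many initial terms of the nest.

\smallskip
The property of $B$ mentioned in the introduction follows from (P2).

\begin{lemma}\label{onelift}
Let $F=f^k$ map a piece $P$ that meets $B$ onto a piece $V$. Then $F:P\cap B\to V\cap B$ is a homeomorphism. For every piece $Y\subseteq V$, at most one component of $F^{-1}(Y)$ in $P$ meets $B$.
\end{lemma}

\begin{proof}
Away from the root, $f^k|_B$ is a covering. So the preimage in $B$ of the sector $V\cap B$ is a disjoint union of homeomorphic copies of it. Each copy lies in $P$ or is disjoint from $P$. As $P\cap B$ is connected, it equals one copy. Finally, $Y\cap B$ is empty or connected, and hence so is its preimage in $P\cap B$.
\end{proof}

\subsection{Tools from function theory}
The following facts are standard.

\smallskip
\noindent\textbf{(F1)} Let $F:U\to V$ be a proper holomorphic map of degree $D$ between Jordan disks. Let $V'\Subset V$ be a Jordan disk containing its critical values. Then $U'=F^{-1}(V')$ is a Jordan disk, and $\md(U\setminus\ol{U'})=\md(V\setminus\ol{V'})/D$.

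\smallskip
\noindent\textbf{(F2)} Let $U'\Subset U$ be Jordan disks in $\C$ with $\md(U\setminus\ol{U'})\geq\mu>0$. Then $\area U\geq(1+4\pi\mu)\area U'$. The hyperbolic diameter of $U'$ in $U$ is bounded in terms of $\mu$, and so is the distortion on $U'$ of any conformal map $U\to\C$.

\smallskip
\noindent\textbf{(F3)} (Fuglede \cite{Fu}.) A curve family has modulus zero if and only if some Borel function $\rho\geq0$ in $L^2(\C)$ has infinite integral over all of its rectifiable members. This holds for the non-constant curves through a given point. If $\rho_n\to0$ in $L^2$, then there is a subsequence along which $\int_\gamma\rho_n\,ds\to0$ for almost every curve $\gamma$.

\smallskip
A set $E\subseteq\C$ is \emph{negligible for extremal distance}, or NED, if the following holds for any two disjoint continua. The modulus of the family of curves joining them is unchanged when one keeps only the curves that avoid $E$ except at their endpoints.

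\begin{theorem}\label{ned}
\textup{(1) (Ahlfors--Beurling \cite{AB}.)} Let $E\subseteq\C$ be compact and totally disconnected. If every holomorphic function on $\EC\setminus E$ with finite Dirichlet integral is constant, then $E$ is NED.

\textup{(2) (Ntalampekos \cite[Theorem 1.2]{Nt}.)} A countable union of closed NED sets is NED.
\end{theorem}

\section{Crossing the boundary}\label{sec:cross}

The boundary of a piece meets $X$ in a finite set, but the curves through those points have modulus zero. In this section we spread each crossing over a Cantor set, so as to obtain positive modulus.

A \emph{marked piece} is a pair $(P,s)$, where $P$ is a piece meeting $B$ and $s$ is a side of $P$ not contained in $B$. The points of $P$ near $s$ lie in one component of $P\setminus\ol B$, which we denote by $O(P,s)$. A \emph{copy} in $(P,s)$ consists of a marked piece $(P^*,s^*)$ of depth $0$ and an inverse branch $\varphi:P^*\to P$ of an iterate of $f$, such that
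$$\varphi(P^*\cap B)\subseteq P\cap B,\qquad \varphi\big(O(P^*,s^*)\big)\subseteq O(P,s).$$

\begin{lemma}\label{copies}
In every marked piece $(P,s)$ there are two copies with disjoint images.
\end{lemma}

\begin{proof}
Let $Z=\ol{P\cap B}$. As $B$ is connected and not contained in $P$, the set $Z\cap\partial P$ contains a side. So the component $\sigma$ of $\partial P\setminus Z$ containing $s$ is an open arc with two distinct endpoints $w,w'\in Z$. These are not in $B$, because $\partial P\cap B$ is open in $\partial P$ and contained in $Z$. Hence $w,w'\in X\cap\partial P\subseteq\Omega$. The points of $P$ near $\sigma$ avoid $\ol B$, so they belong to $O(P,s)$.

Take $n$ large. List the pieces of depth $n$ in $P$ that have $w$ on their boundary as $R_1,\dots,R_l$, in their order around $w$ starting from $\sigma$. Let $e_0\subseteq\sigma\cap\partial R_1$ be a short open arc ending at $w$, and let $e_i$ be such an arc between $R_i$ and $R_{i+1}$.

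Since $w\in Z$, some $R_i$ meets $B$; take the first one. Then $R_1,\dots,R_{i-1}$ and $e_0,\dots,e_{i-1}$ avoid $\ol B$. Passing through these sets, we see that the points of $R_i$ near $e_{i-1}$ lie in $O(P,s)$.

Let $\varphi:P^*\to R_i$ be the inverse of $f^n|_{R_i}$, given by (P3), and let $s^*$ be the side of $P^*$ containing $f^n(e_{i-1})$. By Lemma \ref{onelift}, $\varphi(P^*\cap B)=R_i\cap B$. In particular $s^*$ is not in $B$, so $(P^*,s^*)$ is a marked piece. The set $\varphi(O(P^*,s^*))$ is connected, avoids $\ol B$ because $f(\ol B)=\ol B$, and contains the points of $R_i$ near $e_{i-1}$. So it lies in $O(P,s)$, and $\varphi$ is a copy.

The same construction works at $w'$. By (P3), the two images are disjoint for large $n$.
\end{proof}

\begin{lemma}\label{gate}
Let $(P,s)$ be a marked piece, and let $\rho\geq0$ be a Borel function in $L^2(\C)$. There is a rectifiable curve in $P$, from $O(P,s)$ to $P\cap B$, that has finite $\rho$-length and meets $X$ in one point. Its endpoints can be chosen outside any given set of zero area.
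\end{lemma}

\begin{proof}
Increasing $\rho$, we may assume that $\rho\geq1$ on $P$, and that every non-constant curve through the finite set $X\cap\partial P$ has infinite $\rho$-length.

Consider $(P,s)$ and the finitely many marked pieces of depth $0$. In each of them fix two disjoint copies. Fix also two round disks, one compactly contained in its intersection with $B$ and one compactly contained in its set $O$.

Start with $(R_0,s_0)=(P,s)$ and $\varphi_0=\mathrm{id}$. Given $\varphi_n:R_n\to P$, compose it with the two copies in $(R_n,s_n)$. Let $\varphi_{n+1}:R_{n+1}\to P$ be the composition whose image carries the smaller integral of $\rho^2$. The metrics $\rho_n=(\rho\circ\varphi_n)|\varphi_n'|$ then satisfy
$$\int_{R_n}\rho_n^2\leq2^{-n}\int_P\rho^2.$$

We use an elementary consequence of Fubini's theorem. Let two independent random points have bounded densities with compact support in a domain $W$. Join them by a polygon in $W$ whose other vertices are chosen uniformly in fixed finite chains of small disks. For any metric $\varrho$, the expected $\varrho$-length of the polygon is at most $A\|\varrho\|_{L^2(W)}$, with $A$ independent of $\varrho$.

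Choose $x_n\in R_n\cap B$ and $y_n\in O(R_n,s_n)$ uniformly in the fixed disks, all independently. Apply the preceding fact to $\rho_n$ in the domains $R_n\cap B$, $O(R_n,s_n)$ and $R_n$, and push the polygons forward by $\varphi_n$. This gives paths
\begin{itemize}
\item $\alpha_n$ in $P\cap B$, from $\varphi_n(x_n)$ to $\varphi_{n+1}(x_{n+1})$;
\item $\alpha_n'$ in $O(P,s)$, from $\varphi_n(y_n)$ to $\varphi_{n+1}(y_{n+1})$;
\item $\alpha_n''$ in $P$, from $\varphi_n(x_n)$ to $\varphi_n(y_n)$.
\end{itemize}
Only finitely many configurations occur, so the expected $\rho$-lengths are at most $A2^{-n/2}$, with $A$ independent of $n$. Hence the sum of all these $\rho$-lengths is almost surely finite.

Since $\rho\geq1$, the concatenations $\alpha_0\alpha_1\cdots$ and $\alpha_0'\alpha_1'\cdots$ are then rectifiable, and the paths $\alpha_n''$ show that they have the same limit. This limit lies in $X$. It is not on $\partial P$, by our choice of $\rho$. The two concatenations and their limit form the required curve.
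\end{proof}

\begin{proposition}\label{loops}
Let $P$ be a piece and $y\in X\cap P$. There are a neighborhood $N$ of $y$, a round disk $\Delta$ with $2\Delta\subseteq P\cap B$, and a family $\Gamma$ of closed curves in $P$ with $\Mod\Gamma>0$, such that every $\gamma\in\Gamma$ meets $\Delta$, meets $X$ in a finite set, and winds once around each point of $N$.
\end{proposition}

\begin{proof}
Choose $n$ with $Y_n(y)\subseteq P$. Let $\gamma_0$ be a Jordan curve in $P$ that surrounds $Y_n(y)$ and avoids the finitely many Julia points lying in no piece of depth $n$. The pieces of depth $n$ that meet $\gamma_0$ lie in $P$, and their closures omit $y$. Let $N$ be a disk about $y$ whose closure avoids these closed pieces and $\gamma_0$. Let $\Gamma_0$ be the family of closed rectifiable curves in $P\setminus\ol N$ that wind once around $y$ and meet $X$ in a finite set.

Given $\rho\in L^2(\C)$, we find a curve of finite $\rho$-length in $\Gamma_0$. By compactness, $\gamma_0\cap X$ is covered by finitely many arcs, each a component of $\gamma_0\cap R$ for a piece $R$ of depth $n$. Such an arc ends on two sides of $R$. Replace it by a path in $R$ that runs from the first endpoint to $R\cap B$, and from there to the second endpoint. Whenever an endpoint lies on a side $s$ outside $B$, pass between $O(R,s)$ and $R\cap B$ along a curve from Lemma \ref{gate}. Since $\ol R$ is a closed disk avoiding $\ol N$, the winding number does not change.

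Apart from the curves given by Lemma \ref{gate}, the new closed curve consists of finitely many compact paths in the open set $P\setminus(X\cup\ol N)$. We may assume that their endpoints $x$ satisfy $\int_P\rho(\zeta)|\zeta-x|^{-1}\,d\area(\zeta)<\infty$, as this holds almost everywhere. These paths can then be replaced by nearby polygons of finite $\rho$-length. By (F3), $\Mod\Gamma_0>0$.

Every curve of $\Gamma_0$ meets $B$, since $B$ is connected, meets $N$ and contains $\infty$. Cover $P\cap B$ by countably many round disks $\Delta$ with $2\Delta\subseteq P\cap B$. By subadditivity, the curves of $\Gamma_0$ meeting one suitable disk have positive modulus.
\end{proof}

\section{The bounded degree case}\label{sec:bd}

Let $X_{\rm bd}$ be the set of points of bounded degree type. Throughout this section $U\subseteq\C$ is a round disk, and $h:U\to\C$ is a bounded continuous injection that is holomorphic on $U\setminus X$. Fix a Whitney decomposition of $U\setminus X$ into squares.

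\begin{proposition}\label{whitney}
For every $z\in X_{\rm bd}\cap U$ there is a number $H$ such that
\begin{equation}\label{near}
\dist(z,S)\leq H\diam S,\qquad \dist(h(z),h(S))\leq H\diam h(S)
\end{equation}
for arbitrarily small Whitney squares $S$.
\end{proposition}

\begin{proof}
Take $P'\Subset P$ and $n_k$ from (P5), and let $D$ bound the degrees. Passing to a subsequence, assume that $f^{n_k}(z)\to y\in X\cap P$. Let $N,\Delta,\Gamma$ be given by Proposition \ref{loops}. For large $k$, the piece $W=P_{n_k}(z)$ lies in $U$, and $F=f^{n_k}:W\to P$ maps $z$ into $N$.

The disk $2\Delta$ contains no critical value of $F$. Let $\Delta_1,\dots,\Delta_l$, with $l\leq D$, be the components of $F^{-1}(\Delta)$, and let $\zeta_i\in\Delta_i$ be the preimage of the center. Put
$$t=\min_i\ \max_{g\in\{\mathrm{id},h\}}\frac{|g(z)-g(\zeta_i)|}{\diam g(\Delta_i)}.$$
We claim that $t$ is bounded independently of $k$.

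Assume $t>1$, and let $g_i$ realize the maximum for the index $i$. Let $v_i$ be the function
$$\frac1{\log t}\,\log\frac{|g_i-g_i(\zeta_i)|}{\diam g_i(\Delta_i)}$$
on $W$, truncated to take values in $[0,1]$. It is continuous and vanishes on $\Delta_i$. Put $\rho_i=|\nabla v_i|$ on $\{0<v_i<1\}\setminus X$ and $\rho_i=0$ elsewhere. Then $\int\rho_i^2\leq2\pi/\log t$.

Let $\gamma\in\Gamma$ avoid the critical values of $F$, as almost every curve does. Its full preimage is a cycle whose winding number around $z$ equals that of $\gamma$ around $F(z)$. So some closed lift $\tilde\gamma$, covering $\gamma$ one or more times, has non-zero winding number around $z$. This lift meets some $\Delta_i$. The curve $g_i(\tilde\gamma)$ winds around $g_i(z)$, so it cannot stay in the open disk with center $g_i(\zeta_i)$ and radius $|g_i(z)-g_i(\zeta_i)|$. Hence $v_i$ takes both values $0$ and $1$ on $\tilde\gamma$. As $f(X)\subseteq X$, the lift meets $X$ in a finite set, and therefore $\int_{\tilde\gamma}\rho_i\,ds\geq1$.

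It follows that the metric
$$\rho(w)=\sum_{F(\zeta)=w}\ \sum_i\frac{\rho_i(\zeta)}{|F'(\zeta)|}$$
gives length at least $1$ to almost every curve of $\Gamma$. By the Cauchy--Schwarz inequality,
$$0<\Mod\Gamma\leq\int\rho^2\leq\frac{2\pi D^3}{\log t}.$$
This proves the claim.

Take $i$ realizing the minimum. Let $S$ be a Whitney square containing $\zeta_i$, and let $\delta$ be the distance from $\zeta_i$ to $\partial(U\setminus X)$. The inverse branch $\Delta\to\Delta_i$ extends conformally to $2\Delta$, with values in $U\setminus X$. So Koebe's theorem gives
$$\diam\Delta_i\leq A\delta,\qquad \diam h(\Delta_i)\leq A|h'(\zeta_i)|\delta.$$
Moreover $\delta$ is comparable to $\diam S$, and $|h'(\zeta_i)|\delta$ is comparable to $\diam h(S)$. With the claim, this yields \eqref{near}. Finally, $\delta\leq\diam W\to0$ as $k\to\infty$, by (P4).
\end{proof}

\begin{corollary}\label{bd}
The set $X_{\rm bd}$ has zero area. For almost every curve $\gamma$ in $U$, the set $h(\gamma\cap X_{\rm bd})$ has zero one-dimensional Hausdorff measure.
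\end{corollary}

\begin{proof}
Take $h=\mathrm{id}$ and $U\supset X$ in Proposition \ref{whitney}. It shows that no point of $X_{\rm bd}$ is a density point of $X$, which gives the first assertion.

For the second, fix an integer $H$, and let $X_H$ be the set of points of $X\cap U$ that satisfy \eqref{near} for arbitrarily small $S$. It suffices to treat $X_H$. Let $S^*$ be the disk concentric with $S$ of radius $(H+2)\diam S$, and put
$$\rho_\varepsilon=\sum_{\diam S<\varepsilon}\frac{\diam h(S)}{\diam S}\,\mathbf 1_{S^*}.$$
By Bojarski's lemma \cite{Bo}, dilating the disks in a positive combination of indicator functions by a fixed factor multiplies its $L^2$ norm by a bounded amount. Together with Koebe's theorem, this gives
$$\int\rho_\varepsilon^2\leq A\sum_{\diam S<\varepsilon}(\diam h(S))^2\leq A\sum_{\diam S<\varepsilon}\area h(S),$$
with constants depending only on $H$. The right side tends to $0$ with $\varepsilon$.

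Let $\gamma$ be a non-constant rectifiable curve, and let $\varepsilon$ be small. Suppose that $\diam S<\varepsilon$ and that some $z\in\gamma$ satisfies \eqref{near}. Then $\gamma$ has length at least $\diam S$ inside $S^*$. The images $h(z)$ of all such points lie in a set of diameter at most $(2H+1)\diam h(S)$. So $h(\gamma\cap X_H)$ is covered by sets whose diameters add up to at most $(2H+1)\int_\gamma\rho_\varepsilon\,ds$. Now apply (F3).
\end{proof}

\section{The persistently recurrent case}\label{sec:pr}

Fix $\Lambda\subseteq X$, $c$ and the nest $Q_j\supset Q_j'$ as in (P5) and (P6). The ends of the points of $\Lambda$ are single points, and $\Lambda$ is a compact set disjoint from $\Omega$. So there is a depth $n_0\geq1$ with the following property. If $\mc V$ is the family of pieces of depth $n_0$ that meet $\Lambda$, then the closure of each $V\in\mc V$ omits $\beta$, omits the critical points outside $\Lambda$, and contains at most one critical point. Put
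$$C=C_\Lambda=\Big\{z\in X:\ f^k(z)\in\bigcup_{V\in\mc V}\ol V\ \text{ for all }k\geq0\Big\}.$$
This set is compact, forward invariant, and contains $\Lambda$. Every $z\in X$ with $\omega(z)=\Lambda$ is eventually mapped into $C$. The goal of this section is the following result.

\begin{proposition}\label{pr}
For every $k\geq0$, the compact set $f^{-k}(C)$ has zero area and is NED.
\end{proposition}

\subsection{Tiles}
Since $\beta\notin C$, the set $C$ avoids $\Omega$, and hence avoids the boundary of every piece. Call a piece \emph{admissible} if it meets $C$ and has depth at least $n_0$. An admissible piece meets $B$, and its critical points belong to $\Lambda$. So when an iterate of $f$ maps an admissible piece onto a piece of depth at least $n_0$, \emph{all of its critical values lie in $\Lambda$}.

An admissible piece contains no periodic critical end. By (P4), every point of $C$ therefore has a trivial end. By compactness, the diameters of admissible pieces tend to zero uniformly with the depth. In particular $C$ is totally disconnected.

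We drop more terms of the nest so that $Q_1$ is admissible. Let $Q$ be one of the pieces $Q_j$ or $Q_j'$. A \emph{$Q$-tile} is a component $T$ of $\bigcup_{k\geq0}f^{-k}(Q)$ that meets $C$. It is a piece, and $f^r(T)=Q$, where $r\geq0$ is the first entry time. The pieces $T,f(T),\dots,f^r(T)$ are distinct $Q$-tiles, so they are disjoint. Hence the degree of $f^r|_T$ is at most the product of the local degrees of $f$ at its critical points. Let $D$ be the maximum of this product and $D_0$. Every point of $\Lambda$ lies in a $Q$-tile, since its orbit accumulates at $c$.

For a $Q_j'$-tile $T$, let $T^+$ be the component of $f^{-r}(Q_j)$ containing $T$. By (P6) and (F1), $T$ is the full preimage of $Q_j'$ in $T^+$. Consequently
\begin{equation}\label{collar}
\Lambda\cap T^+\subseteq T,\qquad \md(T^+\setminus\ol T)\geq m/D.
\end{equation}

\subsection{The area of the tiles}

\begin{proposition}\label{decay}
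There is $\theta<1$ such that the total area $a_j$ of the $Q_j$-tiles is at most $A\theta^j$, with $A$ independent of $j$.
\end{proposition}

\begin{proof}
Each $Q_{j+1}$-tile, and each $Q_{j+1}'$-tile, lies in a $Q_j'$-tile. So it suffices to show that, for large $j$, the $Q_{j+1}'$-tiles miss a definite proportion of the area of each $Q_j'$-tile $T$.

Let $s\leq r$ be the first time at which $f^s(T^+)$ contains a critical point $c'$. It exists because $c\in Q_j$. By \eqref{collar}, $c'$ lies in the $Q_j'$-tile $W=f^s(T)$. The map $f^s$ is conformal on $T^+$, so it has bounded distortion on $T$. It sends $Q_{j+1}'$-tiles in $T$ to $Q_{j+1}'$-tiles in $W$. It is therefore enough to treat $W$.

Let $Y_0$ be the $Q_{j+1}'$-tile containing $c'$. Since $Q_{j+1}\subseteq Q_j'$, we have $Y_0^+\subseteq W$. By \eqref{collar} and (F2), the set $W\setminus Y_0$ occupies a definite proportion of $W$.

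On the piece of $\mc V$ containing $c'$, the map $f$ is conformally equivalent to a power map. Let $\tau$ generate its deck group. Then $\tau$ preserves $W$ and $Y_0$, and $|\tau'(c')|=1$. For large $j$ the piece $W$ is small, so $|\tau'|^2\geq1/2$ on $W$.

Let $E$ be the union of the $Q_{j+1}'$-tiles in $W$ other than $Y_0$, and let $Y$ be one of them. Since $Y$ is a disk that omits the only fixed point of $\tau$, the pieces $\tau^{\pm1}(Y)$ differ from $Y$. They have the same image under $f$ as $Y$, and $Y$ meets $B$. By Lemma \ref{onelift}, they do not meet $B$.

Suppose that $\tau(Y)$ meets a tile $Y'\subseteq E$. The two pieces are nested, so $\tau(Y)\supseteq Y'$ or $\tau^{-1}(Y')\supseteq Y$. Then $\tau(Y)$ or $\tau^{-1}(Y')$ meets $B$, which we have just excluded. Hence $E$ and $\tau(E)$ are disjoint subsets of $W\setminus Y_0$, and
$$\area E\leq\tfrac23\area(W\setminus Y_0).$$
So at least one third of $W\setminus Y_0$ is free of $Q_{j+1}'$-tiles.
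\end{proof}

\subsection{The cost of a piece}
For a Jordan disk $P$, let $\mc D(P)$ be the space of continuous real functions in $W^{1,2}_{\rm loc}(P)$ with finite Dirichlet integral. Write $\mc E(u,E)=\int_E|\nabla u|^2$. A \emph{modification} of $u\in\mc D(P)$ is a function in $\mc D(P)$ that equals $u$ outside a compact subset of $P$. It is \emph{flat} if it is constant near each point of $C\cap P$.

The \emph{cost} $\kappa(P)$ of an admissible piece is the infimum of the numbers $K\geq1$ such that every $u\in\mc D(P)$ has a flat modification $\tilde u$ with
$$\mc E(\tilde u,P)\leq K\,\mc E(u,P).$$
The Dirichlet integral is conformally invariant and $f(C)\subseteq C$. So, for admissible pieces,
\begin{equation}\label{invariance}
\kappa(P)\leq\kappa(f^k(P))\quad\text{whenever }f^k|_P\text{ is conformal.}
\end{equation}

\begin{lemma}\label{cutoff}
Let $P$ be a Jordan disk. Let $\chi:P\to[0,1]$ be locally Lipschitz and equal to $1$ outside a hyperbolic disk of radius $L$. Every $u\in\mc D(P)$ has a modification $\tilde u$ that is constant on $\{\chi=0\}$ and satisfies
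$$\mc E(\tilde u,E)\leq2\big(1+L\,\mc E(\chi,E)\big)\,\mc E(u,P)$$
for every Borel set $E\subseteq P$.
\end{lemma}

\begin{proof}
Let $x$ be the center of the given disk. Take a hyperbolic disk $P_1\Subset P$ about $x$, so large that the given disk lies in $\{\dist_{P_1}(x,\cdot)\leq2L\}$. Replace $u$ in $P_1$ by the harmonic function with the same boundary values. The result $u_1$ is a modification of $u$, and $\mc E(u_1,P)\leq\mc E(u,P)$.

Identify $(P_1,x)$ with the unit disk and its center, and write $u_1-u_1(0)=\operatorname{Re}\sum_{n\geq1}b_nz^n$. Then $\mc E(u_1,P_1)=\pi\sum n|b_n|^2$. Wherever $\chi<1$, the Cauchy--Schwarz inequality gives
$$|u_1(z)-u_1(0)|^2\leq\frac{\mc E(u,P)}\pi\,\log\frac1{1-|z|^2}\leq L\,\mc E(u,P).$$
So $\tilde u=u_1(x)+\chi\,(u_1-u_1(x))$ satisfies
$$|\nabla\tilde u|^2\leq2|\nabla u_1|^2+2L\,\mc E(u,P)\,|\nabla\chi|^2.$$
Integrate over $E$.
\end{proof}

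Some points of $C$ never enter $Q_j$, and so lie in no $Q_j$-tile. For $n\geq n_0$, let $\mc R_{j,n}$ be the family of pieces of depth $n$ that contain such a point.

\begin{lemma}\label{leftover}
Fix $j$.

\textup{(1)} The supremum $\kappa_j$ of the costs of the $Q_j$-tiles is finite.

\textup{(2)} The costs of the pieces in $\mc R_{j,n}$ are bounded by a number $K_j$ independent of $n$, and their total area tends to $0$ as $n\to\infty$.

\textup{(3)} For every $n\ge n_0$, each compact set $C'\subseteq C$ is covered by finitely many disjoint pieces meeting $C'$, each of which is a $Q_j$-tile or belongs to $\mc R_{j,n}$.
\end{lemma}

\begin{proof}
Choose $s$ such that the admissible pieces of depth $n_0+s$ are compactly contained in the pieces of $\mc V$. In each $V\in\mc V$ choose Jordan disks $V'\Subset V''\Subset V$, where $V'$ contains all admissible pieces of that depth in $V$. Fix a smooth function $\chi_V:V\to[0,1]$ equal to $0$ on $V'$ and to $1$ outside $V''$.

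Let $P$ be an admissible piece of depth $n$, and suppose that $F=f^{n-n_0}:P\to V$ has degree at most $M$. Its critical values lie in $V'$. By (F1) and (F2), the hyperbolic diameter of $F^{-1}(V'')$ in $P$ is bounded in terms of $M$. So is the energy of $\chi_V\circ F$, and this function vanishes near $C\cap P$. Lemma \ref{cutoff} then bounds $\kappa(P)$ in terms of $M$. This proves (1), because the $Q_j$-tiles are mapped onto $Q_j$ with degree at most $D$.

Also, the admissible pieces of depth $n+s$ in $P$ lie in $F^{-1}(V')$. By (F2), their total area is at most $\lambda(M)\area P$, where $\lambda(M)<1$.

Each critical point in $\Lambda$ lies in a $Q_j$-tile. So for large $n$ the pieces in $\mc R_{j,n}$ contain no critical point. Since $f$ maps pieces of $\mc R_{j,n+1}$ to pieces of $\mc R_{j,n}$, one bound $M$ serves for all pieces of $\bigcup_n\mc R_{j,n}$. The two preceding paragraphs now give (2).

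For (3), the $Q_j$-tiles and the pieces in $\mc R_{j,n}$ form an open cover of $C$. Take a finite subcover of $C'$ by pieces meeting $C'$, and keep its maximal members.
\end{proof}

\subsection{The cost grows subexponentially}

\begin{lemma}\label{additive}
Let $g:W\to Q_i$ be a proper holomorphic map of degree at most $D$ from a Jordan disk, with critical values in $Q_i'$. If $g(x)\in Q_i'$, then
$$\dist_W(x,z)\leq\dist_{Q_i}(g(x),g(z))+A\qquad(z\in W),$$
where $A$ depends only on $D$ and $m$.
\end{lemma}

\begin{proof}
Uniformize both disks so that $x$ and $g(x)$ become $0$. Then $g$ is a Blaschke product. By (F1) and (F2), its zeros lie in $\{|z|\leq r_0\}$ for some $r_0=r_0(D,m)<1$. Hence $|g'|\leq A_1(D,m)$ on the closed unit disk, and $1-|g(z)|\leq A_1(1-|z|)$. The claim follows with $A=\log(2A_1)$.
\end{proof}

\begin{proposition}\label{subexp}
There is a constant $A$ such that
\begin{equation}\label{recursion}
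\kappa_{j+k}\leq Ak\,\big(D^{k+1}+\kappa_{j+1}\big)\qquad(j\geq1,\ k\geq2).
\end{equation}
Consequently $\kappa_j^{1/j}\to1$.
\end{proposition}

The point of \eqref{recursion} is that the degree $D^{k+1}$ is added to $\kappa_{j+1}$, rather than multiplied by it.

\begin{proof}
Let $T$ be a $Q_{j+k}$-tile and $u\in\mc D(T)$. Let $F:T\to Q_j$ be the composition
$$T\longrightarrow Q_{j+k}\longrightarrow Q_{j+k-1}\longrightarrow\cdots\longrightarrow Q_j$$
of the first entry map with the maps of (P6). Its degree is at most $D^{k+1}$. We flatten $u$ in two steps.

\smallskip
\emph{Step 1: the part over $Q_j'$.} Identify the annulus $Q_j\setminus\ol{Q_j'}$ with a flat cylinder of circumference $1$ and height at least $m$. Let $t$ be the height above the inner boundary. Define $\chi$ on $Q_j$ to be $0$ on $\ol{Q_j'}$ and for $t\leq m/4$, to be $1$ for $t\geq m/2$, and to be linear in $t$ in between. Then $\mc E(\chi,Q_j)=4/m$. By (F2), the set $\{\chi<1\}$ has bounded hyperbolic diameter in $Q_j$.

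Choose $x\in T$ that is sent to $c$ by the first entry map. Its successive images in the pieces $Q_i$ belong to $\Lambda$, and so to $Q_i'$. The same is true of the critical values of each factor of $F$. Applying Lemma \ref{additive} to the $k+1$ factors, we find that $\chi\circ F=1$ outside the hyperbolic disk in $T$ of radius $Ak$ about $x$.

Lemma \ref{cutoff} now gives a modification $u_1$ of $u$ that is constant on $F^{-1}(Q_j')$ and satisfies
\begin{align}
\mc E(u_1,T)&\leq Ak\,D^{k+1}\,\mc E(u,T),\label{total}\\
\mc E(u_1,E)&\leq Ak\,\mc E(u,T)\quad\text{if $F$ is injective on the Borel set }E.\label{sheet}
\end{align}

\emph{Step 2: the part over the annulus.} The set $C'=C\cap(Q_j\setminus Q_j')$ is compact. Take $n$ larger than the depth of $Q_{j+1}$. By Lemma \ref{leftover}(3), cover $C'$ by finitely many disjoint pieces $Y$ meeting $C'$, each a $Q_{j+1}$-tile or a member of $\mc R_{j+1,n}$. These pieces are at least as deep as $Q_j'$, so they lie in $Q_j\setminus Q_j'$ and contain no critical value of $F$. Hence $F$ maps each component of $F^{-1}(Y)$ in $T$ conformally onto $Y$.

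By Lemma \ref{onelift}, at most one of these components meets $C$. Call it $\tilde Y$, if it exists. The pieces $\tilde Y$ cover the part of $C\cap T$ outside $F^{-1}(Q_j')$, and \emph{$F$ is injective on their union $E$}. Let $E_n$ be the preimage in $T$ of the union of the pieces in $\mc R_{j+1,n}$.

In each $\tilde Y$, replace $u_1$ by a flat modification of energy at most $2\kappa(\tilde Y)\,\mc E(u_1,\tilde Y)$. The result $u_2$ is a flat modification of $u$ in $T$. By \eqref{invariance},
$$\mc E(u_2,T)\leq\mc E(u_1,T)+2\kappa_{j+1}\,\mc E(u_1,E)+2K_{j+1}\,\mc E(u_1,E_n).$$
The function $u_1$ does not depend on $n$, and by Lemma \ref{leftover}(2) the sets $E_n$ decrease to a set of zero area. So the last term tends to $0$ as $n\to\infty$. With \eqref{total} and \eqref{sheet}, this proves \eqref{recursion}.

\smallskip
We may assume $A\geq1$. Fix $k$ and iterate \eqref{recursion} in steps of length $k-1$. Since every $\kappa_i$ is finite, we obtain
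$$\limsup_{j\to\infty}\kappa_j^{1/j}\leq(Ak)^{1/(k-1)}.$$
Let $k\to\infty$, and recall that $\kappa_j\geq1$.
\end{proof}

\subsection{Proof of Proposition \ref{pr}}
For each $j$, choose $n\geq j$ so large that the total area of $\mc R_{j,n}$ is at most $1/(jK_j)$. Let $\mc C_j$ be the cover of $C$ given by Lemma \ref{leftover}(3). By Propositions \ref{decay} and \ref{subexp},
\begin{equation}\label{sum}
\sum_{Y\in\mc C_j}\kappa(Y)\area Y\leq\kappa_ja_j+1/j\longrightarrow0.
\end{equation}
In particular $C$ has zero area, and so does $f^{-k}(C)$. The diameters of the pieces in $\mc C_j$ tend to zero uniformly.

Let $U\subseteq\C$ be open, and let $\phi$ be holomorphic on $U\setminus C$ with $\phi'\in L^2$. We claim that $\phi'$ extends holomorphically to $U$.

Take a real function $\psi\in C_c^\infty(U)$. In each $Y\in\mc C_j$ that meets its support, replace $\psi$ by a flat modification of energy at most $2\kappa(Y)\,\mc E(\psi,Y)$. For large $j$, the resulting function $\psi_j$ has compact support in $U$ and is locally constant near $C$. By \eqref{sum},
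$$\int|\nabla(\psi_j-\psi)|^2\leq6\|\nabla\psi\|_\infty^2\sum_{Y\in\mc C_j}\kappa(Y)\area Y\longrightarrow0.$$
Choose $\eta\in C_c^\infty(U\setminus C)$ equal to $1$ near the support of $d\psi_j$. Then
$$\int d\phi\wedge d\psi_j=\int d(\eta\phi)\wedge d\psi_j=0.$$
In the limit we get $\int\phi'\,\partial_{\bar z}\psi=0$. By Weyl's lemma, this proves the claim.

Finally, let $\phi$ be holomorphic on $\EC\setminus f^{-k}(C)$, with finite Dirichlet integral. Using $f^k$ as a local coordinate, we see from the claim that $\phi'$ extends across every point that is not critical for $f^k$. As $\phi'\in L^2$, it also extends across the finitely many remaining points. So $\phi'$ is an entire function in $L^2(\C)$, and it vanishes. Theorem \ref{ned}(1) completes the proof. \qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Proof of Theorem \ref{main}}
We first consider the boundary $X$ of an immediate root basin. Only finitely many sets $\Lambda$ occur in (P5), since each is the limit set of a critical point. Let $E$ be the union of the pre-periodic points of $X$ and of all the sets $f^{-k}(C_\Lambda)$. By (P5),
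$$X\subseteq X_{\rm bd}\cup E.$$
So $X$ has zero area, by Corollary \ref{bd} and Proposition \ref{pr}. Moreover $E$ is NED, by Proposition \ref{pr} and Theorem \ref{ned}(2).

Let $h:U\to\EC$ be a continuous injection that is holomorphic off $X$. The question is local, so we may assume that $U$ is a round disk in $\C$ and that $h$ is bounded. Let $R\Subset U$ be an annulus bounded by Jordan curves $F_0$ and $F_1$. Let $v$ be a smooth function on $\C$ equal to $0$ on $h(F_0)$ and to $1$ on $h(F_1)$. Put $\rho=|\nabla(v\circ h)|$ on $U\setminus X$ and $\rho=0$ elsewhere.

Consider the curves joining $F_0$ to $F_1$ that avoid $E$ except at their endpoints. Since $E$ is NED, this family has modulus $1/\md R$. Each of these curves contains a subcurve $\gamma$ in $\ol R$ from $F_0$ to $F_1$. For almost every one of them, Corollary \ref{bd} shows that $v(h(\gamma\cap X))$ has measure zero. Then $v\circ h$ takes almost every value of $[0,1]$ on $\gamma\setminus X$, and so $\int_\gamma\rho\,ds\geq1$. Therefore
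$$\frac1{\md R}\leq\int\rho^2\leq\int|\nabla v|^2.$$
Taking the infimum over $v$ gives $\md h(R)\leq\md R$. By the characterization of quasiconformal maps through moduli of annuli \cite[Chapter I]{LV}, the map $h$ is $1$-quasiconformal, hence holomorphic. So $X$ is conformally removable.

Next, let $B'$ be any component of $B_f$, with $f^k(B')=B$ an immediate root basin. Then $\partial B'\subseteq f^{-k}(\partial B)$. Away from finitely many points, this last set is locally a conformal image of a part of $\partial B$. So $\partial B'$ has zero area and is conformally removable. As there are countably many components, $Z_f$ has zero area.

Finally, let $h:U\to\EC$ be a continuous injection that is holomorphic off a closed subset of $Z_f$. Let $S$ be the set of points of $U$ that have no neighborhood on which $h$ is holomorphic. It is closed in $U$ and contained in $Z_f$. If $S\neq\emptyset$, Baire's theorem gives an open set $U'\subseteq U$ and a component $B'$ of $B_f$ with $\emptyset\neq S\cap U'\subseteq\partial B'$. This contradicts the removability of $\partial B'$. \qed

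\begin{proof}[Proof of Corollary \ref{welding}]
By \cite{WYZ}, $\partial B$ is a Jordan curve. If another Jordan curve has the same welding, the conformal maps between corresponding complementary components glue to a homeomorphism of $\EC$. It is holomorphic off $\partial B$, so it is a M\"obius map by Theorem \ref{main}.
\end{proof}

\subsection{Concluding remarks}

(1) By the argument of Section \ref{reduction}, Theorem \ref{main} has a quasiconformal form. A continuous injection that is $K$-quasiconformal off a closed subset of $Z_f$ is $K$-quasiconformal.

(2) The curve in Corollary \ref{welding} need not be a quasicircle. Already for cubic Newton maps, $\partial B$ can contain a parabolic periodic point (see \cite{RWY}), and $B$ then has a cusp there.

(3) We make no claim about the area or the removability of the whole Julia set. Propositions \ref{decay} and \ref{subexp} both depend on Lemma \ref{onelift}, which fails when $B$ is replaced by a completely invariant set.

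\end{document}
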